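\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\M{\mathbf M}
\def\F{\mathbf F}
\def\LL{\mathbf L}
\def\CC{\mathbf C}
\def\HH{\mathcal H}
\def\X{\mathfrak X}
\def\eps{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Minimal hypersurfaces with arbitrary boundary]{A mountain pass theorem for minimal hypersurfaces with arbitrary fixed boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed submanifold $\gamma$ of codimension two which bounds two homologous, strictly stable, embedded minimal hypersurfaces bounds a third minimal hypersurface. No convexity condition is imposed on $\gamma$. This answers a question of White in the oriented setting. The third solution is smooth up to the boundary and its image is embedded away from $\gamma$, but its interior may touch $\gamma$. Touching cannot be avoided in general: we construct a link in $\R^3$ which bounds exactly two embedded minimal surfaces, both strictly stable.
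\end{abstract}
\maketitle

\section{Introduction}

Suppose that two strictly stable embedded minimal hypersurfaces of $\R^{n+1}$ have the same boundary $\gamma$. Does $\gamma$ bound a third minimal hypersurface? This question is due to White, and is recorded as question (Q) in \cite{DR}. For parametrized surfaces, results of this kind go back to Morse and Tompkins \cite{MT} and Shiffman \cite{Sh}.

De Lellis and Ramic \cite{DR} gave a positive answer when $\gamma$ lies in the boundary of a strictly convex domain and the two hypersurfaces meet only along $\gamma$ and enclose a region. Montezuma \cite[Theorem 1.1]{Mo} showed that it is enough for them to be homologous. Marques, Montezuma and Neves \cite{MMN} then proved Morse inequalities for generic $\gamma$ and $n\le 6$. In all these works $\gamma$ is contained in the convex boundary of the ambient manifold. Convexity confines the min-max varifold to a wedge of angle less than $\pi$ along $\gamma$, and their boundary regularity theory rests on this.

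We remove the convexity assumption. A minimal hypersurface can then come back and touch its own boundary, so we need the following notion.

\begin{defi}\label{def-ae}
A minimal immersion $\iota:\Sigma^n\to M^{n+1}$ of finite area, smooth up to $\partial\Sigma$, is an \emph{almost embedded minimal hypersurface with boundary $\gamma$} if:
\begin{enumerate}
\item[(a)] $\iota$ maps $\partial\Sigma$ diffeomorphically onto $\gamma$;
\item[(b)] $\sing\Sigma=\overline{\iota(\Sigma)}\setminus\iota(\Sigma)$ is closed, is disjoint from $\gamma$ and has Hausdorff dimension at most $n-7$, and $\iota$ is proper as a map into $M\setminus\sing\Sigma$;
\item[(c)] $\iota(\Sigma)\setminus\gamma$ is an embedded hypersurface, and on each component of $\Sigma$ the map $\iota$ is injective outside $\iota^{-1}(\gamma)$.
\end{enumerate}
\end{defi}

If $n\le6$, then $\Sigma$ is compact. If no interior point is mapped to $\gamma$, then $\iota(\Sigma)$ is an embedded hypersurface with boundary $\gamma$, and we call $\Sigma$ embedded. Here is the main theorem.

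\begin{thm}\label{thm-A}
Let $M^{n+1}$, $n\ge2$, be a compact, connected, oriented Riemannian manifold whose boundary is empty or strictly mean convex. Let $\gamma^{n-1}$ be any closed, embedded, oriented, smooth submanifold of $M$. Let $\Gamma_1\neq\Gamma_2$ be homologous, compact, smooth, embedded, oriented minimal hypersurfaces with $\partial\Gamma_i=\gamma$ and without closed components. Suppose that each $\Gamma_i$ is strictly stable or, more generally, a local minimizer in the sense of Section \ref{s-notation}.

Then there is an almost embedded minimal hypersurface $\Sigma$ with boundary $\gamma$ which has a component whose image lies neither in $\Gamma_1$ nor in $\Gamma_2$. The interior of $\Sigma$ does not meet $\partial M$. In particular, $\Sigma$ is embedded if $\gamma\subset\partial M$.
\end{thm}

The last sentence contains \cite[Theorem 1.1]{Mo}. As in that theorem, the new component may be closed. In Euclidean space this cannot happen, and we obtain an answer to White's question.

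\begin{cor}\label{cor-A}
Let $\gamma^{n-1}\subset\R^{n+1}$, $n\ge2$, be any closed oriented submanifold which is the boundary of two distinct compact, smooth, embedded, oriented, strictly stable minimal hypersurfaces. Then $\gamma$ bounds an almost embedded minimal hypersurface $\Sigma$ with a component contained in neither of them. If $n\le 6$ and $\gamma$ lies outside a meager set of smooth embeddings, then $\Sigma$ is embedded.
\end{cor}

One would like $\Sigma$ to be embedded for every $\gamma$. That statement is false.

\begin{thm}\label{thm-ex}
There is a smooth oriented link $\gamma\subset\R^3$ with three components which bounds exactly three compact immersed minimal surfaces. Two of them are embedded, oriented and strictly stable, with oriented boundary $\gamma$. The third is almost embedded but not embedded.
\end{thm}

We do not know whether there is such an example with connected boundary. We also do not treat non-orientable $\Gamma_i$.

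Theorem \ref{thm-A} comes from a min-max theorem. Let $S$ be a smooth embedded hypersurface with boundary $\gamma$ which is a local minimizer. We only use hypersurfaces that do not cross $S$, namely the currents $T_E=S+\partial 1_E$, where $E\subset M$ has finite perimeter. We write $\LL(\Omega)$ for the mountain pass value of $\M(T_E)$ between $E=\varnothing$ and $E=\Omega$; see \eqref{width}.

\begin{thm}\label{thm-B}
Let $M$ and $\gamma$ be as in Theorem \ref{thm-A}. Suppose that $S$ and $T_\Omega$ are smooth embedded minimal hypersurfaces with boundary $\gamma$ in the interior of $M$, that $S$ is a local minimizer, and that
\[
\LL(\Omega)>\max\{\M(S),\M(T_\Omega)\}.
\]
Then there is an almost embedded minimal hypersurface with boundary $\gamma$ and area $\LL(\Omega)$ whose varifold is a limit of varifolds $|T_{E_k}|$.
\end{thm}

The difficulty is boundary regularity, since the wedge along $\gamma$ now has angle $2\pi$. Pointwise curvature estimates fail in such a wedge, as one sees by rescaling half of Enneper's surface, which minimizes area \cite{W-enn}. We prove two substitutes. The first, Theorem \ref{L1}, says that two-sided stable hypersurfaces with boundary $\gamma$ and bounded area satisfy locally
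\[
\int_{\Sigma\cap\{\operatorname{dist}(\cdot,\gamma)<\rho\}}|A|\le C|\log\rho|^{-1/2},
\]
with no wedge condition at all. The second, Proposition \ref{eps-reg}, is a pointwise estimate which holds when the normal along $\gamma$ omits an arc of directions.

Several ideas come from earlier work. The min-max scheme is that of Almgren and Pitts \cite{Pi}, with the pairs of open sets of \cite{CD}. Starting from an old solution of largest area is a device of \cite{DR,Mo}, and our way of finding a neighboring solution resembles \cite{ST}. The angle around $\gamma$ was used by Hardt and Simon \cite{HS} to classify tangent cones, and stable surfaces bounded by a line were studied by P\'erez \cite{Pe}. Slices of small total curvature appear in \cite{SS,TW}. Proposition \ref{eps-reg} combines an inequality of the type in \cite{SS} with De Giorgi iteration, following Bellettini \cite{Be}. Wang and Zhang \cite{WZ1,WZ2} have built other tilt functions for capillary and branched hypersurfaces. The curve of Theorem \ref{thm-ex} has a component drawn on a minimal surface, a type of configuration that is excluded from the counting theorem of Hoffman and White \cite{HW}.

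\subsection*{Organization}
Section \ref{s-notation} contains notation and the results we quote. Sections \ref{s-tight} and \ref{s-am} construct the min-max varifold. Section \ref{s-tools} proves the boundary estimates. Theorem \ref{thm-B} is proved in Section \ref{s-B}, Theorem \ref{thm-A} and its corollary in Section \ref{s-A}, and Theorem \ref{thm-ex} in Section \ref{s-ex}.

\section{Notation and min-max definitions}\label{s-notation}

\subsection{Local minimizers}
Our notation for currents and varifolds is that of \cite{Pi,Si}. Thus $\M(T)$ is the mass of $T$, $|T|$ is the induced varifold, and $\F$ is the varifold metric. For a set $E$, $|E|$ is its volume. We regard $M$ as a domain in a closed manifold. We fix an open neighborhood $\hat M$ so thin that the distance $d$ to $M$ satisfies $\Delta d>0$ on $\hat M\setminus M$.

For $u\in BV(\hat M;\mathbb Z)$, let $\partial u$ be the boundary in $\hat M$ of the current $u[\hat M]$. In particular $\partial 1=0$. If $\partial T=\gamma$, then
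\begin{equation}\label{submod}
\M(T+\partial(u\vee v))+\M(T+\partial(u\wedge v))\le\M(T+\partial u)+\M(T+\partial v).
\end{equation}
Indeed, away from $\gamma$ we can write locally $T=\partial w$, and this is the usual inequality for the total variations of $w+u$ and $w+v$. If also $\spt T\subset M$ and $u$ has compact support, the divergence theorem for $|u|\nabla d$ gives
\begin{equation}\label{outer}
\M(T+\partial(u1_M))\le\M(T+\partial u).
\end{equation}

We call $T$ a \emph{local minimizer in} an open set $U$ if $\M(T+\partial u)\ge\M(T)$ whenever $u$ has compact support in $U$ and $\|u\|_{L^1}$ is small enough. We omit $U$ when $U=\hat M$. Smooth embedded strictly stable hypersurfaces are local minimizers, by \cite[Theorem 1.1]{IM}. A local minimizer minimizes mass in every sufficiently small ball $B$. In fact, a better competitor would satisfy $\M(\partial u)\le2\|T\|(B)$, which makes $\|u\|_{L^1}$ small.

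\begin{lemma}\label{trunc}
Let $T+\partial\psi$ be a local minimizer and let $v\ge\psi$. Suppose that $u-v$ has compact support, and either has small $L^1$ norm or is supported in a small ball. Then $\M(T+\partial(u\vee\psi))\le\M(T+\partial u)$. If instead $v\le\psi$, the same holds for $u\wedge\psi$.
\end{lemma}

\begin{proof}
Since $|u\wedge\psi-\psi|\le|u-v|$, we have $\M(T+\partial(u\wedge\psi))\ge\M(T+\partial\psi)$. Now use \eqref{submod}. The other case is symmetric.
\end{proof}

\subsection{Regular varifolds and quoted results}
Let $V$ be an integral varifold supported in $M$ and stationary in $\hat M\setminus\gamma$. We say that $V$ is \emph{regular off $\gamma$} if $\spt\|V\|\setminus\gamma$ is an embedded hypersurface outside a relatively closed set of dimension at most $n-7$. We say that $V$ is \emph{regular} if, in addition, near each $p\in\gamma$
\begin{equation}\label{local-form}
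V=|\Sigma_0|+m|P|.
\end{equation}
Here $\Sigma_0$ is a smooth embedded minimal hypersurface with boundary $\gamma$, $m\ge0$ is an integer, and $P$ is a smooth embedded minimal disc with $p$ in its interior.

\begin{lemma}\label{immersion}
A regular varifold is induced by an almost embedded minimal hypersurface with boundary $\gamma$.
\end{lemma}

\begin{proof}
Suppose that $m\ge1$ in \eqref{local-form}. By regularity off $\gamma$ and unique continuation, either $\Sigma_0\subset P$ or $\Sigma_0\cap P\subset\gamma$ near $p$. The first alternative holds on an open and closed subset $\gamma'$ of $\gamma$. Complete the smooth part of $\spt\|V\|\setminus\gamma$ by attaching, as separate charts, the discs $P$ and, at points of $\gamma\setminus\gamma'$, the half-discs $\Sigma_0$. We get an immersed manifold with boundary $\gamma\setminus\gamma'$. On it the multiplicity $\vartheta$ of $V$ equals one near the boundary, and it is locally constant except for a jump by one across $\gamma'$. Take for $\Sigma$ the disjoint union, over $j\ge1$, of the closures of the sets $\{\vartheta\ge j\}$ in this manifold.
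\end{proof}

By a \emph{stable hypersurface} in an open set we mean a two-sided, embedded, stable minimal hypersurface which is relatively closed up to a singular set of dimension at most $n-7$. We use the following known facts.

\begin{enumerate}
\item[(F1)] (Schoen and Simon \cite{SS}.) Stable hypersurfaces without boundary and with bounded areas, for smoothly converging metrics, subconverge to a stationary integral varifold. Its support is smooth and embedded outside a set of dimension at most $n-7$, and the convergence is smooth and graphical away from that set. If the limit is close enough to a hyperplane in a ball where the metric is nearly Euclidean, then in the half-size ball it is a sum of ordered graphs with small gradient.

\item[(F2)] (Hardt and Simon \cite{HS}; Steinbr\"uchel \cite{St} for Riemannian metrics.) Let $T$ have boundary $\gamma$ and minimize mass in small balls of an open set. Then in that set $|T|$ is regular, with $\Sigma_0\subset P$ in \eqref{local-form} whenever $m\geq 1$.

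\item[(F3)] (Maximum principle \cite{SW,W-mp}.) The support of a stationary varifold cannot touch the boundary of a strictly mean convex region from inside. A stationary integral varifold on one side of a connected minimal hypersurface $D$ is the sum of an integer multiple of $|D|$ and a varifold whose support misses $D$.

\item[(F4)] (Allard \cite{A1,A2}.) Let $W$ be integral and stationary off $\gamma$, with $\|W\|(\gamma)=0$. Its area ratios are locally bounded in terms of its mass, and its tangent varifolds are cones, also at points of $\gamma$. There is $\eta_0>0$ such that, if $p\in\gamma\cap\spt\|W\|$ and the area ratio in a small ball about $p$ is at most $\frac12+\eta_0$, then near $p$ the varifold $W$ is a smooth multiplicity one hypersurface with boundary $\gamma$, with uniform estimates. The interior statement holds with $1$ in place of $\frac12$.

\item[(F5)] (Pitts \cite{Pi}; Schoen and Simon \cite{SS}.) A varifold that is almost minimizing in an open set, in the sense of \cite[3.1]{Pi}, is stationary there. If it is stationary in $U$ and almost minimizing in all small annuli about each point of $U$, then in $U$ it is integral, and its support is smooth and embedded outside a set of dimension at most $n-7$.
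\end{enumerate}

\subsection{Min-max definitions}
Let $S$ and $\Omega$ be as in Theorem \ref{thm-B}. Let $\mathcal C$ be the class of subsets of $M$ with finite perimeter. For $E\in\mathcal C$ put
\[
T_E=S+\partial1_E,\qquad V_E=|T_E|,\qquad F(E)=\M(T_E).
\]
A \emph{$\delta$-chain} is a finite sequence $E_0,\dots,E_q$ in $\mathcal C$ with $|E_i\triangle E_{i+1}|\le\delta$. Define
\begin{equation}\label{width}
\LL=\LL(\Omega)=\sup_{\delta>0}\ \inf\big\{\max_iF(E_i):(E_i)\text{ is a $\delta$-chain from $\varnothing$ to $\Omega$}\big\}.
\end{equation}
Intersecting $\Omega$ with the sublevel sets of a Morse function shows that $\LL<\infty$.

Let $E\in\mathcal C$, and let $u$ be supported in a small ball. Lemma \ref{trunc}, with $\psi=0$ and $\psi=1$, and \eqref{outer} give
\begin{equation}\label{project}
F(E[u])\le\M(T_E+\partial u),\qquad\text{where }E[u]=M\cap\{1_E+u\ge1\}.
\end{equation}
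Note that $|E[u]\triangle E[u']|\le\|u-u'\|_{L^1}$.

Near $p\in\gamma$ we use \emph{adapted coordinates} $z=(y,x_1,x_2)\in\R^{n-1}\times\R^2$. Here $y$ are normal coordinates of $\gamma$ at $p$, $x_1$ is the signed distance to $\gamma$ inside a smooth extension of $S$, and $x_2$ is the signed distance to this extension. We write $(r,\theta)$ for polar coordinates in the $x$-plane, $Y=\{x=0\}$, and $H_\beta$ for the closed half-hyperplane $\{\theta=\beta\}$. Then $\gamma=Y$ and $S=H_0$. Along $Y$, the fields $\partial_{x_1},\partial_{x_2}$ are orthonormal and normal to $Y$. We put $An(s,t)=\{s<|z|<t\}$.

\section{Interpolation and pull-tight}\label{s-tight}

\begin{lemma}\label{interp}
There are chains $(E^k_i)_i$ from $\varnothing$ to $\Omega$ such that, as $k\to\infty$,
\[
\max_iF(E_i^k)\to\LL,\qquad\max_i\big(|E^k_i\triangle E^k_{i+1}|+\M(T_{E^k_i}-T_{E^k_{i+1}})\big)\to0.
\]
\end{lemma}

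\begin{proof}
Let $s$ be small. Cover $M$ by balls $B_s(p_j)$ such that the balls $B_{2s}(p_j)$ have bounded overlap. Start with an $s^{n+1/2}$-chain on which $F\le\LL+s$.

If a member $E$ has $\|T_E\|(B_{2s}(p_j))>s^{1/2}$ for some $j$, replace it by $E\setminus B_{2s}(p_j)$. This lowers $F$ by at least $s^{1/2}-Cs^n$. After at most $Cs^{-1/2}$ steps no such ball is left. The end points have not changed, and we now have a $Cs^{n+1/2}$-chain.

Let $E,E'$ be consecutive members. By the coarea formula there are radii $s_j\in(s,2s)$ such that the spheres $\partial B_{s_j}(p_j)$ carry no mass of $S$, $T_E$ or $T_{E'}$, and
\[
\sum_j\HH^n\big((E\triangle E')\cap\partial B_{s_j}(p_j)\big)\le Cs^{n-1/2}.
\]
Put $Q_j=B_{s_j}(p_j)\setminus\bigcup_{l<j}B_{s_l}(p_l)$. Change $E$ into $E'$ in one cell $Q_j$ at a time, treating first the cells with $\|T_{E'}\|(Q_j)\le\|T_E\|(Q_j)$. All intermediate sets have $F\le\max\{F(E),F(E')\}+Cs^{n-1/2}$. Each step has mass at most $2s^{1/2}+Cs^{n-1/2}$. Let $s\to0$.
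\end{proof}

Let $\X$ be the space of smooth vector fields on $M$ that are tangent to $\partial M$, to $S$ and to $\gamma$. Their flows satisfy $\Phi_\#T_E=T_{\Phi(E)}$. The \emph{critical set} of a sequence of chains is the compact set of all subsequential limits of $V_{E^k_{i_k}}$ which have mass $\LL$.

\begin{prop}\label{tight}
There are chains $(E^k_i)_i$ from $\varnothing$ to $\Omega$ with
\[
\max_iF(E_i^k)\to\LL,\qquad\max_i\big(|E^k_i\triangle E^k_{i+1}|+\F(V_{E^k_i},V_{E^k_{i+1}})\big)\to0,
\]
such that every $V$ in the critical set satisfies $\|V\|(\gamma)=0$ and $\|V\|(B_s(p))\le C_ps^n$ for all $p\in M$ and $s>0$.
\end{prop}

\begin{proof}
Choose $X_m\in\X$, $m\ge2$, with $\|X_m\|_{C^m}\le2^{-m}$ and with $C^1$-dense span. For a varifold $V$ in $M$ of mass at most $\LL+1$, put
\[
e(V)=\sum_m\delta V(X_m)^2,\qquad X_V=-\sum_m\delta V(X_m)X_m.
\]
These depend continuously on $V$, and $\delta V(X_V)=-e(V)$, $\|X_V\|_{C^2}^2\le e(V)$. So, for a fixed small $\tau$, the time $\tau$ flow $\Phi_V$ of $X_V$ lowers the mass of $V$ by at least $\tau e(V)/2$.

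Replace each member $E$ of the chains of Lemma \ref{interp} by $\Phi_{V_E}(E)$. The end points stay fixed. The steps still tend to zero, by uniform continuity and the perimeter bounds. If the new masses tend to $\LL$ along some sequence of members, then $e(V_E)\to0$ and $\Phi_{V_E}\to\mathrm{id}$. Hence $\delta V=0$ on $\X$ for every $V$ in the new critical set.

Each $p\in M$ is the center of coordinates, orthonormal at $p$, in which $M$, $S$ and $\gamma$ are cones. Radial fields in these coordinates belong to $\X$, so the usual monotonicity argument bounds $\|V\|(B_s(p))$. Finally, in adapted coordinates take cutoff functions $\zeta,\chi\geq0$ with $\chi=1$ near $0$. The field $\zeta(y)\chi(r/\rho)\,r\partial_r$ belongs to $\X$. Its divergence on $n$-planes is uniformly bounded, is at least $\zeta$ on $\gamma$, and tends to zero off $\gamma$ as $\rho\to0$. Thus $\|V\|(\gamma)=0$.
\end{proof}

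\section{The almost minimizing condition}\label{s-am}

\begin{defi}
An \emph{$(\eps,\delta)$-descent} of $E\in\mathcal C$ in an open set $U$ is a $\delta$-chain $E=E_0,\dots,E_q$ with $E_i\triangle E\Subset U$, $F(E_i)\le F(E)+\delta$ and $F(E_q)\le F(E)-\eps$. A varifold $V$ is \emph{almost minimizing} in $U$ if for every $\eps>0$ there are $\delta>0$ and $E\in\mathcal C$ such that $\F(V_E,V)<\eps$ and $E$ has no $(\eps,\delta)$-descent in $U$.
\end{defi}

\subsection{Existence}

\begin{prop}\label{comb}
The critical set of Proposition \ref{tight} contains a varifold $V$ with the following property. For every $p$ there is $r_p>0$ such that $V$ is almost minimizing in $B_{r_p}(p)\setminus\overline B_s(p)$ for all $s>0$.
\end{prop}

\begin{proof}
It suffices to find $V$ which, for every $p$ and $t>0$, is almost minimizing in one member of the pair
\begin{equation}\label{pair}
B_t(p),\qquad\hat M\setminus\overline B_{5t}(p).
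\end{equation}
Suppose there is none. By compactness of the critical set, there are $\eps>\eta>0$ and finitely many pairs \eqref{pair} with the following property. For large $k$, every member $E$ of the $k$-th chain with $F(E)\ge\LL-\eta$ has $(\eps,1/k)$-descents in both sets of one of these pairs. Call such members \emph{high}, and fix a pair and two descents for each. We take $\eta$ so small that $\varnothing$ and $\Omega$ are not high.

Below, $o(1)$ tends to zero as $k\to\infty$, uniformly along the chain. Call two sets \emph{linked} if they are joined by an $o(1)$-chain on which $F\le\LL-\eta+o(1)$. Consecutive members that are not high are linked. We make three further observations.

(i) The ends of the two descents of a high member are linked. Indeed, from the end of the first we can perform the second and then undo the first.

(ii) If a high member $E$ has a neighbor that is not high, then $F(E)\le\LL-\eta+o(1)$. So this neighbor is linked to the ends of the descents of $E$.

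(iii) Let $E,E'$ be neighboring high members, with pairs given by $(p,t)$ and $(p',t')$, where $t\le t'$. One set $U'$ of the second pair misses $B_{2t}(p)$. Let $(E_a)_{a\le q}$ be the descent of $E$ in $B_t(p)$, and $(E'_b)_{b\le q'}$ that of $E'$ in $U'$. For $s\in(t,2t)$ put
\[
E_{a,b}=(E_a\cap B_s(p))\cup(E_b'\setminus B_s(p)).
\]
By the coarea formula, the mean value of $F(E_{0,0})$ over $s$ is at most
\[
\int\phi\,d\|T_E\|+\int(1-\phi)\,d\|T_{E'}\|+t^{-1}|E\triangle E'|\le\LL+o(1),
\]
where $\phi$ is a Lipschitz function depending only on $(p,t)$. Fix $s$ with $F(E_{0,0})\le\LL+o(1)$. Then $F(E_{a,b})\le\LL-\eps+o(1)$ whenever $a=q$ or $b=q'$. Also $E_{q,0}$ is $o(1)$-close to $E_q$, and $E_{0,q'}$ is $o(1)$-close to $E'_{q'}$. So $E_q$ and $E'_{q'}$ are linked.

It follows that $\varnothing$ and $\Omega$ are linked, which contradicts \eqref{width}.
\end{proof}

\subsection{Interior regularity and replacements}
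Fix the varifold $V$ of Proposition \ref{comb}.

In a small ball or annulus $U$ that misses $\gamma$, our almost minimizing condition implies that of Pitts. Indeed, his competitors are sequences of currents $T_i$, fine in the flat norm, with $T_0=T_E$ and $\spt(T_i-T_E)\subset U$. By the isoperimetric lemma \cite[1.14]{Al} and the constancy theorem, $T_i=T_E+\partial u_i$, where the $u_i$ are supported in $U$ and $\|u_{i+1}-u_i\|_{L^1}$ is small. By \eqref{project}, a competitor that lowers the mass gives a descent $E[u_i]$.

By (F5), $V$ is therefore stationary in a punctured ball about each point of $\hat M\setminus\gamma$. The puncture is removable, since $\|V\|(B_s(p))\le C_ps^n$ and $n\ge2$. By (F5) again, $V$ is regular off $\gamma$.

\begin{prop}\label{repl}
Let $p\in\gamma$, let $\rho_0$ be small, and let $0<s<\rho_0$. Then $V$ is a limit of varifolds $V_{E_k^*}$ such that $T_{E_k^*}$ is a local minimizer in the annulus $An=An(s,\rho_0)$ about $p$.
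\end{prop}

\begin{proof}
Let $U\Supset An$ be an annulus in which $V$ is almost minimizing. Take $E_k$ with $V_{E_k}\to V$ and with no $(1/k,\delta_k)$-descent in $U$. Consider the $\delta_k$-chains that start at $E_k$, change it only inside $\overline{An}$, and have $F\le F(E_k)$. Let $E_k^*$ minimize $F$ among their ends. It exists, because the $L^1$ limit of a minimizing sequence can be appended to one of the chains. By \eqref{project}, $T_{E_k^*}$ is a local minimizer in $An$.

We have $F(E_k)-1/k\le F(E_k^*)\le F(E_k)$, and $E_k^*$ has no $(1/k,\delta_k)$-descent in $U$. So a subsequential limit $V^*$ of $V_{E_k^*}$ has mass $\LL$, equals $V$ outside $\overline{An}$, and is almost minimizing in $U$. As above, it is regular off $\gamma$.

No component of the smooth part of $V$ or $V^*$ in $\hat M\setminus\gamma$ is contained in $\overline{An}$. Otherwise we could test its stationarity with $r\partial_r$, which vanishes on $\gamma$ and has positive divergence on every $n$-plane near $p$. By unique continuation and the constancy theorem, $V^*=V$ off $\gamma$. Since the masses agree and $\|V\|(\gamma)=0$, we get $V^*=V$.
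\end{proof}

\section{Tools for regularity}\label{s-tools}

In this section $g$ is a smooth metric on $B_4\subset\R^{n+1}$, sufficiently close to the Euclidean metric in $C^4$, for which $\partial_{x_1},\partial_{x_2}$ are orthonormal and normal to $Y$ along $Y$. Rescaled adapted coordinates have these properties. Also, $\Sigma$ is a stable hypersurface in $B_4$ of area at most $\Lambda$. Either it has no boundary, or $\partial\Sigma=Y\cap B_4$ and it is smooth near $Y$. Stability refers to variations that vanish on $\partial\Sigma$. Constants depend on $n$ and $\Lambda$, and $\nabla$ is the gradient on $\Sigma$.

Let $\nu$ be the unit normal, $A$ the second fundamental form, and
\[
Q(\phi,\psi)=\int_\Sigma\nabla\phi\cdot\nabla\psi-(|A|^2+\mathrm{Ric}(\nu,\nu))\phi\psi,\qquad Q(\phi)=Q(\phi,\phi).
\]
By (F4), the singular set has zero capacity. Hence $|A|\in L^2_{loc}$, and $Q\ge0$ on bounded functions of finite Dirichlet energy that vanish on $\partial\Sigma$ and near $\partial B_4$. For the same reason the singular set does not affect our integrations by parts.

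Let $e_1,\dots,e_{n+1}$ be the Gram--Schmidt frame of $\partial_{y_1},\dots,\partial_{y_{n-1}},\partial_{x_1},\partial_{x_2}$. Put $N=(g(\nu,e_a))_a\in S^n$. Let $N^Y$ be its component in $Y$, and $w=|N^Y|$. Regard $A$ as a symmetric trace-free matrix with $AN=0$. With a suitable sign convention, the Codazzi equation gives
\begin{equation}\label{gauss}
\nabla N=A+O(1),\qquad\Delta N=-|A|^2N+O(|A|+1).
\end{equation}

\subsection{An integral curvature estimate}

\begin{lemma}\label{basic}
We have $\HH^n(\Sigma\cap B_3\cap\{r<\rho\})\le C\rho$ and $\int_{\Sigma\cap B_3}r|\nabla\theta|^2\le C$.
\end{lemma}

\begin{proof}
Let $a=\min\{r/\rho,1\}$, and let $\zeta$ be a cutoff function equal to one on $B_3$. The ambient Hessian of $r$ is $r\,d\theta^2+O(1)$. So the Lipschitz field $X=\zeta a\operatorname{grad}r$, which vanishes on $Y$, satisfies
\[
\dv_\Sigma X=\zeta\big(a'|\nabla r|^2+ar|\nabla\theta|^2\big)+O(1).
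\]
On $\{r<\rho\}$ the bracket equals $\rho^{-1}(|\nabla x_1|^2+|\nabla x_2|^2)\ge(2\rho)^{-1}$. Integration gives the first bound, and letting $\rho\to0$ gives the second.
\end{proof}

\begin{lemma}\label{interior}
There is $\eps_0>0$ such that, if $B_s(z)\subset B_3\setminus\partial\Sigma$ and $s\le\eps_0$, then
\[
\int_{\Sigma\cap B_{s/2}(z)}|A|\le\frac Cs\int_{\Sigma\cap B_s(z)}w+Cs^n.
\]
If $\int_{\Sigma\cap B_s(z)}w\le\eps_0s^n$, then $z$ is not a singular point.
\end{lemma}

\begin{proof}
Suppose first that $\int w\le\eps_0s^n$. A rescaled limit as in (F1) with $w=0$ is invariant under translations along $Y$. So it has no singular points and is flat. By compactness, if $\eps_0$ is small, $\Sigma$ is smooth in $B_{3s/4}(z)$, with $|A|\le1/s$ and $w\le1/2$.

Since $w\le1/2$, the tangential parts of $e_1,\dots,e_{n-1}$ are uniformly independent. As $A$ is trace-free, this gives $|A|\le C(|\nabla N^Y|+1)$. By \eqref{gauss} and interior estimates on each sheet, $|\nabla N^Y|\le Cs^{-n-1}\int w+C$ in $B_{s/2}(z)$. The inequality follows.

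If $\int w>\eps_0s^n$, it is enough to note that stability gives $\int_{\Sigma\cap B_{s/2}(z)}|A|\le Cs^{n-1}$.
\end{proof}

\begin{thm}\label{L1}
If $\partial\Sigma=Y\cap B_4$, then for $0<\rho\le\rho(n,\Lambda)$,
\[
\int_{\Sigma\cap B_1\cap\{r<\rho\}}|A|\le C|\log\rho|^{-1/2}.
\]
\end{thm}

\begin{proof}
Let $X$ be $\partial_{y_1}$ times a cutoff function equal to one on $B_3$, and put $f=g(X,\nu)$. Then $f=0$ on $\partial\Sigma$.

\emph{Step 1: $Q(|f|)\le C$.} The flow of $X$ preserves $\partial\Sigma$, so the second derivative of area along it is $Q(f)$. By the general second variation formula, this derivative is a boundary integral of $g(D_XX,\eta)$, with $\eta$ the conormal, plus an integral bounded by $C\int_\Sigma|X|^2+|DX|_{T\Sigma}|^2$. If $\Sigma$ is singular, we first multiply $X$ by capacity cutoffs. Hence $Q(|f|)=Q(f)\le C$.

\emph{Step 2: for $t\le1$,}
\begin{equation}\label{log}
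\int_{\Sigma\cap B_2\cap\{t\le r\le2t\}}\frac{|\nabla f|^2}{(|f|+\sqrt t)^2}\le\frac Ct.
\end{equation}
Let $0\le\zeta\le1$ equal one on this region, be supported in $B_3\cap\{t/2<r<4t\}$, and satisfy $|\nabla\zeta|\le C/t$. By Lemma \ref{basic}, $\|\nabla\zeta\|_{L^2}\le Ct^{-1/2}$. Put
\[
\psi=\frac{\zeta^2}{|f|+\sqrt t},\qquad I^2=\int_\Sigma\frac{\zeta^2|\nabla f|^2}{(|f|+\sqrt t)^2}.
\]
The term with $|A|^2$ has a favorable sign, so $-Q(|f|,\psi)\ge I^2-Ct^{-1/2}I-C$. On the other hand, the Cauchy--Schwarz inequality for $Q$ and Step 1 give
\[
|Q(|f|,\psi)|\le CQ(\psi)^{1/2}\le C\|\psi\|_{W^{1,2}}\le Ct^{-1/2}(I+t^{-1/2}).
\]
Hence $I^2\le C/t$.

\emph{Step 3: we claim that}
\begin{equation}\label{tilt}
\int_{\Sigma\cap B_{3/2}\cap\{r<\rho\}}\frac{|f|}r\le C|\log\rho|^{-1/2}.
\end{equation}
On $\Sigma\cap B_2$ consider
\[
h=\operatorname{sign}(f)\,\frac{\log(1+|f|/\sqrt r)}{\log(8/r)},\qquad\omega=\min\{r,\rho\}\,d\theta\wedge dy_2\wedge\dots\wedge dy_{n-1}.
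\]
The function $h$ is bounded, $hf\ge0$, and
\[
|\nabla h|\le\frac C{\log(8/r)}\Big(\frac{|\nabla f|}{|f|+\sqrt r}+\frac1r\Big).
\]
Let $\chi\geq 0$ be a cutoff function in $B_2$, equal to one on $B_{3/2}$. We sum \eqref{log} and the area bound of Lemma \ref{basic} over $t=2^{-j}$, $j\ge0$, and obtain
\begin{equation}\label{sum}
\int_\Sigma|\nabla(\chi h)|^2\,\frac{\min\{r,\rho\}^2}r\le C\sum_{j\ge0}\frac{\min\{1,2^j\rho\}^2}{(j+1)^2}\le\frac C{|\log\rho|}.
\end{equation}
The restriction of $\omega$ to $\Sigma$ has norm at most $C\min\{r,\rho\}|\nabla\theta|$. The form
\[
d\omega=1_{\{r<\rho\}}\,r^{-1}dx_1\wedge dx_2\wedge dy_2\wedge\dots\wedge dy_{n-1}
\]
restricts to $\pm1_{\{r<\rho\}}\,r^{-1}(\det g)^{-1/2}f\,d\HH^n$, with a fixed sign. Apply Stokes' theorem to $\chi h\omega$. There is no boundary term: $\omega$ is bounded, and $h\to0$ at $Y$ because $f=O(r)$ on the smooth hypersurface $\Sigma$. Thus
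\[
\int_{\Sigma\cap\{r<\rho\}}\frac{\chi hf}r\le C\int_\Sigma|\nabla(\chi h)|\min\{r,\rho\}|\nabla\theta|\le C|\log\rho|^{-1/2},
\]
by the Cauchy--Schwarz inequality, \eqref{sum} and Lemma \ref{basic}. If $r\le1/8$ and $|f|\ge r^{1/4}$, then $|h|\ge1/8$. So $|f|\le8hf+r^{1/4}$. By Lemma \ref{basic}, the integral of $r^{-3/4}$ over $\Sigma\cap B_2\cap\{r<\rho\}$ is at most $C\rho^{1/4}$. This proves \eqref{tilt}.

\emph{Step 4.} The same argument applies to each $\partial_{y_i}$, so \eqref{tilt} holds with $w$ in place of $|f|$. Cover $B_1\cap\{0<r<\rho\}$ by balls $B_{s/2}(z)$ with $s=r(z)/2$, so that the balls $B_s(z)$ have bounded overlap. Then $\sum s^n\le C\rho$. Summing Lemma \ref{interior} over these balls proves the theorem.
\end{proof}

\subsection{A pointwise curvature estimate}
Let $S^1$ be the unit circle of $Y^\perp$. Along $\partial\Sigma$ we have $N\in S^1$.

\begin{lemma}\label{G}
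Let $J\subset S^1$ be a non-empty open arc and let $\lambda>0$. There is a smooth function $G$ on $\R^{n+1}\setminus\{0\}$, homogeneous of degree one, such that $G(\xi)\ge|\xi^Y|$, $G<\lambda$ on $S^1\setminus J$, and
\[
\tr\big(A\,D^2G(\xi)\,A\big)\ge|A|^2
\]
for every unit vector $\xi$ and every symmetric trace-free matrix $A$ with $A\xi=0$.
\end{lemma}

\begin{proof}
Let $S^2$ be the unit sphere of $\R\times Y^\perp$, with first coordinate $t$. The open set $S^2\setminus(S^1\setminus J)$ is connected and contains two hemispheres, so its first Dirichlet eigenvalue is less than $2$. Choose a smooth connected domain compactly contained in it, symmetric in $t$ and containing $\{|t|\ge1/2\}$, whose first eigenvalue is $\lambda_1<2$. Extend the first eigenfunction by zero and mollify it with a rotation invariant kernel. We get a smooth $\varphi\ge0$, even in $t$, which vanishes on $S^1\setminus J$, is positive on $\{|t|\ge1/2\}$, and satisfies $(\Delta+2)\varphi\ge(2-\lambda_1)\varphi$. Since $(\Delta+2)t^2=2-4t^2$, the function $h=K_0\varphi+t^2$ satisfies $(\Delta+2)h\ge1$ for large $K_0$.

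Extend $h$ homogeneously with degree one, and put $G_1(\xi)=h(|\xi^Y|,\xi^\perp)$. This is smooth away from the origin because $h$ is even. For $0<\sigma\le1$ put $G_0(\xi)=(|\xi^Y|^2+\sigma^2|\xi^\perp|^2)^{1/2}$.

Given $\xi$ and $A$, choose a unit vector $e\in Y$ with $\xi^Y\in\R e$. Let $Y'=Y\cap e^\perp$, and let $\Pi$ be the two-plane orthogonal to $\xi$ in $\R e\oplus Y^\perp$. Put $a=|\pi_{Y'}A|$, where $\pi$ denotes orthogonal projection. Since $G_0$ is the norm of an inner product and $G_0(\xi)\le1$, we have $D^2G_0(\xi)\ge\pi_{Y'}$. So $\tr(A\,D^2G_0\,A)\ge a^2$.

Let $A_0$ be the trace-free part of the block of $A$ on $\Pi$. Then $|A-A_0|\le Ca$ and $A_0^2=\frac12|A_0|^2\pi_\Pi$. The trace of $D^2G_1(\xi)$ on $\Pi$ is $(\Delta+2)h\ge1$. Therefore
\[
\tr(A\,D^2G_1\,A)\ge\tfrac12|A_0|^2-C(a|A_0|+a^2)\ge\tfrac14|A|^2-C'a^2,
\]
where $C'$ does not depend on $\sigma$. Take $G=(4C'+1)G_0+4G_1$, with $\sigma$ small.
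\end{proof}

A \emph{book} is a finite sum of varifolds $|H_\beta|$, with repetitions allowed. The $H_\beta$ are its pages.

\begin{prop}\label{eps-reg}
Let $\Sigma_j$ be hypersurfaces as above, for metrics that converge smoothly to the Euclidean one. Suppose that $|\Sigma_j|$ converges in $B_4$ to a book, and that $N$ omits a fixed open arc $J\subset S^1$ along $\partial\Sigma_j$. Then for large $j$ there are no singular points in $B_1$, and $\sup_{\Sigma_j\cap B_1}|A|\to0$.
\end{prop}

\begin{proof}
Shrink $J$ so that it contains neither unit normal of any page. Fix $\lambda\le1/8$ and write $G$ for $G\circ N$, with $G$ given by Lemma \ref{G}. Constants may now depend on $G$. By \eqref{gauss} and homogeneity,
\[
\Delta G+|A|^2G\ge|A|^2-C(|A|+1).
\]
For $k\in[\lambda,2\lambda]$, the function $v=(G-k)^+$ vanishes near $\partial\Sigma_j$, and $\Delta G+|A|^2(G-k)\ge\frac12|A|^2-C$. For a cutoff function $\phi$, stability gives
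\[
0\le Q(\phi v)\le\int v^2(|\nabla\phi|^2+C\phi^2)-\int\phi^2v\big(\Delta G+|A|^2(G-k)\big).
\]
As $G$ is bounded and $|\nabla G|\le C(|A|+1)$, we deduce
\[
\int\phi^2v|\nabla v|^2\le C\int_{\{v>0\}}|\nabla\phi|^2+\phi^2.
\]

Let $a_i$ be the area of $\{G>(2-2^{-i})\lambda\}\cap B_{2+2^{-i}}$ in $\Sigma_j$. By varifold convergence, $a_0\to0$ as $j\to\infty$. For $\phi$ supported in $B_3$, the Sobolev inequality \cite{HSp} and the Cauchy--Schwarz inequality now give
\[
\|\phi v^{3/2}\|_{L^{n/(n-1)}}\le C\|\phi\|_{C^1}\,\HH^n(\{v>0\}\cap\spt\phi).
\]
Hence $a_{i+1}\le C^{i+1}a_i^{n/(n-1)}$. For large $j$ this forces $a_i\to0$, so $w\le G\le2\lambda$ in $B_2$. Since $\lambda$ was arbitrary, $\sup_{\Sigma_j\cap B_2}w\to0$.

By Lemma \ref{interior} there are no singular points in $B_2$. Suppose that $|A|$ were unbounded in $B_{3/2}$. Point picking and Schauder estimates would give a smooth Euclidean minimal hypersurface, possibly with flat boundary, with $w\equiv0$ and $|A|=1$ at some point. This is impossible, because $w\equiv0$ and minimality imply $A\equiv0$. So $|A|$ is bounded in $B_{3/2}$. Smooth limits again have $w\equiv0$, so $|A|\to0$ in $B_1$.
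\end{proof}

\subsection{A barrier}
On the complement of $H_0$ we take $\theta\in(0,2\pi)$.

\begin{lemma}\label{barrier}
There are $c_0,\tau_0>0$, depending only on $n$, with the following property. Let $Z\subset B_3\setminus Y$ be the support of a varifold that is stationary in $B_3\setminus Y$, with $Z\cap H_0=\varnothing$. Let $0\le\beta\le\pi$ and $0<\tau\le\tau_0$. Suppose that the mean curvature of $H_\beta$ has norm at most $c_0\tau$, that $\theta\ge\beta$ on $Z$, and that $\theta\ge\beta+\tau$ on $Z\cap\{r\ge1/2\}$. Then $\theta\ge\beta+c_0\tau$ on $Z\cap B_1$.
\end{lemma}

\begin{proof}
Rotate the $x$-plane so that $H_\beta=\{x_1\ge0,x_2=0\}$, and let $Z'=Z\cap\{\theta\le\beta+\pi/2\}$. Fix $|y_0|\le1$, and let $\varrho$ be the distance from $(y,x_1)$ to $(y_0,1)$. On the annulus $1/2\le\varrho\le1$, the function $\phi=\varrho^{-n}-1$ has $\Delta\phi\ge2n$. Put $\sigma=2^{-n-2}\tau$. If $c_0$ and $\tau_0$ are small, the graphs $x_2=\sigma\phi-t$, for $0\le t\le2^n\sigma$, have mean curvature vector pointing strictly upwards.

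Let $t\ge0$ be the least number such that $x_2\ge\sigma\phi-t$ on the part of $\overline{Z'}$ over the annulus. Then $t\le2^n\sigma$. If $t>0$, equality holds at some point. There $\varrho\ne1$, since $x_2\ge0$, and so $x_1>0$. Also $\varrho\ne1/2$, by the hypothesis on $Z\cap\{r\ge1/2\}$. This contradicts (F3). Thus $t=0$. Taking $y=y_0$, we find $x_2\ge\sigma x_1$ on $Z'\cap B_1\cap\{r\le1/2\}$, and the lemma follows.
\end{proof}

The same lemma holds with $2\pi-\theta$ in place of $\theta$.

\section{Proof of Theorem \ref{thm-B}}\label{s-B}

Let $V$ be the varifold of Proposition \ref{comb}. It has mass $\LL$, is a limit of varifolds $V_E$, and is regular off $\gamma$. By Lemma \ref{immersion}, it remains to prove \eqref{local-form} at each $p\in\gamma$.

Rescale adapted coordinates at $p$, so that we are in the setting of Section \ref{s-tools}. Write $D=H_0$ for the minimal half-disc $S$. By Proposition \ref{repl}, $V=\lim|T_k|$, where $T_k=D+\partial1_{E_k}$ is a local minimizer in $An(1/k,4)$. We pass to subsequences freely.

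\subsection*{Step 1: the approximating hypersurfaces}
In $\{x_1>0\}$ we have $D=\partial1_O$, where $O$ is one side of $D$. There $T_k$ is the sum of the boundaries of $O\cup E_k$ and $O\cap E_k$. In the annulus these are locally minimizing and lie on opposite sides of $D$. By (F3), near $(D\setminus Y)\cap An(1/k,4)$ we have $T_k=\mu D$ with $\mu\in\{0,1,2\}$. We may assume that $\mu$ does not depend on $k$.

If $\mu=0$, then $T_k$ has multiplicity one. By (F2) it is a stable hypersurface $\Sigma_k$ in the annulus, smooth near its boundary $Y$ and disjoint from $D\setminus Y$. If $\mu\ge1$, then $|T_k|=|D|+|\partial1_{E_k}|$ in the annulus. So $\partial1_{E_k}$ is itself a local minimizer, and defines a stable hypersurface $\Sigma_k$ without boundary.

Apply (F3) to the limits of the parts of $\Sigma_k$ on the two sides of $D$. We get
\[
V=m_0|D|+V',\qquad\spt\|V'\|\cap D\subset Y.
\]
If $\mu=0$, then $m_0=m_++m_-$, where $m_+$ counts the sheets of $\Sigma_k$ that approach $D$ with $\theta\to0$, and $m_-$ those with $\theta\to2\pi$. Lemma \ref{barrier}, with $\beta=0$, gives a small $\eps>0$ such that
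\begin{equation}\label{gap}
\eps\le\theta\le2\pi-\eps\quad\text{on }(\spt\|V'\|\setminus Y)\cap B_1.
\end{equation}

\subsection*{Step 2: tangent cones are books}
Let $q\in Y\cap B_1$ and $\rho_j\to0$. Let $\hat\Sigma_j$ be the dilation of $\Sigma_{k_j}$ about $q$ by the factor $1/\rho_j$. We require $k_j\ge k(\rho_j)$, where $k(\rho)$ grows so fast as $\rho\to0$ that $\hat\Sigma_j$, and its parts on each side of $D$, have the same limits as the dilations of their limit varifolds. We call $\hat\Sigma_j$ a \emph{blow-up sequence}. After a linear change of $y$, the metrics converge to the Euclidean one.

Along a subsequence, the dilations of $V$ converge to a cone $\CC=m_0|H_0|+\CC'$, by (F4). In $\R^{n+1}\setminus\{0\}$, $|\hat\Sigma_j|$ converges to $\CC$ if $\mu=0$, and to $\CC-|H_0|$ otherwise. By Lemma \ref{basic}, $\|\CC\|(Y)=0$. By (F1), $\CC$ is smooth off $Y$ outside a set of dimension at most $n-7$.

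By \eqref{gap}, $\theta$ is smooth and bounded near $\spt\|\CC'\|\setminus Y$. For a cutoff function $\zeta\geq0$, the field $X=\zeta(|z|)\,\theta\,\partial_\theta$ satisfies $|X|\le Cr$, so $\delta\CC'(X)=0$. Since $\partial_\theta$ is a Killing field and $\CC'$ is a cone, $\dv_{\CC'}X=\zeta r^2|\nabla\theta|^2$. So $\theta$ is locally constant on the smooth part of $\CC'$, and $\CC$ is a book.

\subsection*{Step 3: the case $\mu\ge1$ or $m_+m_-=0$}
Take a blow-up sequence at $q=0$. Suppose that $\mu=0$ and, say, $m_+=0$. By \eqref{gap}, on each compact set that misses $Y$ we have $\theta\ge\eps/2$ on $\hat\Sigma_j$ for large $j$. Lemma \ref{barrier} then gives
\begin{equation}\label{omit}
\theta\ge c_0\eps/2\quad\text{on }\hat\Sigma_j\setminus Y
\end{equation}
in each compact subset of $\R^{n+1}\setminus\{0\}$, for large $j$. So the conormal along the boundary omits a fixed arc, and hence so does $N$. If $\mu\ge1$ there is no boundary. In both cases Proposition \ref{eps-reg} and (F1) show that $\hat\Sigma_j$ is smooth, with $|A|\to0$, on compact subsets of $\R^{n+1}\setminus\{0\}$.

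Consequently $\hat\Sigma_j$ meets the unit sphere almost orthogonally. Each component of the intersection subconverges smoothly to a local isometry from a compact connected manifold into a great sphere $S^{n-1}$ containing $Y\cap S^n$. We claim that this limit is a diffeomorphism onto $S^{n-1}$ or, for the component with boundary, onto a hemisphere.

If $n\ge3$, this holds because $S^{n-1}$ is simply connected; for the component with boundary we first double it. If $n=2$, a closed component is an embedded curve near a great circle, so it has degree one. The component with boundary is the graph over the great circle of a function $\xi(\varphi)$, $0\le\varphi\le(2i+1)\pi$, which vanishes at both ends. Suppose that $i\ge1$. By embeddedness, $\xi(\varphi+2\pi)-\xi(\varphi)$ has a fixed sign. So $\xi(2\pi)$ and $\xi((2i-1)\pi)$ have opposite signs, and the curve passes the axis $Y$ on both sides. Then $\theta$ covers the circle up to a set of length $o(1)$, which contradicts \eqref{omit}. The claim is proved.

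All this holds for every blow-up sequence at $0$. So, given $\eta>0$, there are a small $\rho_1>0$ and $s_k\to0$ with the following property. For $s_k\le\rho\le\rho_1$, $\Sigma_k$ meets $\partial B_\rho$ at an angle within $\eta$ of $\pi/2$, and each component of the intersection is, after scaling, $\eta$-close in $C^1$ to a great sphere or hemisphere. By transversality, each component of $\Sigma_k\cap An(s_k,\rho_1)$ meets each of these spheres in a single component.

The number of components is bounded. Each subconverges to a varifold whose support contains $0$ and whose area ratios at $0$ are close to $1$, or to $\frac12$ for the component with boundary. The limits of the first kind are stationary in $B_{\rho_1}\setminus\{0\}$, hence in $B_{\rho_1}$. By (F4), near $0$ they are smooth minimal discs. The limit of the second kind is a smooth hypersurface $\Sigma_0$ with boundary $Y$. If $\mu\geq1$ we set $\Sigma_0=D$.

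Two distinct minimal discs through $0$ would cross transversally at points near $0$, by the Hopf lemma. This is impossible for smooth limits of disjoint hypersurfaces. So the discs coincide, and \eqref{local-form} holds.

\subsection*{Step 4: the case $\mu=0$ and $m_+,m_-\ge1$}
We claim that every tangent cone of $V$ at every $q\in Y\cap B_1$ has the form
\begin{equation}\label{flat}
\CC=m_0|H_0|+m'|H_\pi|,\qquad|m_0-m'|=1.
\end{equation}
Take a corresponding blow-up sequence. Off $Y$ it converges smoothly to a book. With Theorem \ref{L1}, this gives $\int|A|\to0$ on compact subsets of $\R^{n+1}\setminus\{0\}$. By the coarea formula and Sard's theorem, there are $y_j$ with $1\le|y_j|\le2$ such that the slice $\hat\Sigma_j\cap\{y=y_j,\ r\le1\}$ is a smooth compact one-manifold on which the total variation of $N$ tends to zero.

This slice has one end point at the center of the disc. It has one end point on the circle $r=1$ for each page of $\CC$, counted with multiplicity, and there $N$ is almost normal to the page. Hence the arc from the center converges to a radius, at some angle $\alpha\in[0,2\pi]$, and all other arcs converge to diameters. The arcs are disjoint, so these diameters coincide. Since $m_0\ge2$, they lie on the $x_1$-axis.

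Suppose that $0<\alpha<\pi$. As $m_+\ge1$, some arc has an end point with $\theta\to0$. It is trapped between $D$ and the arc from the center, so it cannot end near $\theta=\pi$. This is a contradiction. In the same way $m_-\ge1$ excludes $\pi<\alpha<2\pi$. This proves \eqref{flat}.

In particular, all tangent cones of $V'$ at $0$ are supported on $H_\pi$. Fix a small $\tau>0$. For all small $\rho$, Lemma \ref{barrier} applies at scale $\rho$ with any $\beta\le\pi-2\tau$: if $\theta\ge\beta$ on $\spt\|V'\|\setminus Y$ in $B_{3\rho}$, then $\theta\ge\beta+c_0\tau$ on it in $B_\rho$. After finitely many steps on each side, $|\theta-\pi|\le2\tau$ on $\spt\|V'\|\setminus Y$ near $0$.

Now apply (F1) in the balls $B_{r(z)/2}(z)$, for $z\in H_\pi$ near $0$. It shows that near $0$ the varifold $V'$ is a sum of $m'$ ordered minimal graphs over $H_\pi$, with small gradient and zero boundary values. By (F4), each is smooth up to $Y$. By \eqref{flat}, each is tangent to $H_\pi$ along $Y$. By the Hopf lemma, they all coincide with one graph $D'$. Then $P=D\cup D'$ is a stationary $C^1$ hypersurface, so it is smooth. Since $|m_0-m'|=1$, near $0$ we have $V=|D|+m'|P|$ or $V=|D'|+m_0|P|$. This is \eqref{local-form}, and Theorem \ref{thm-B} is proved. \qed

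\section{Proof of Theorem \ref{thm-A}}\label{s-A}

Enlarge $M$ slightly inside $\hat M$, so that the $\Gamma_i$ lie in its interior. This is harmless. By (F3), the hypersurface that we find lies in the original manifold, and its interior misses the original boundary.

Let $\mathcal R$ be the finite set of hypersurfaces that are disjoint unions of components of $\Gamma_1$ and $\Gamma_2$, have boundary $\gamma$, and are homologous to $\Gamma_1$.

\begin{lemma}\label{union}
Every $R\in\mathcal R$ is a local minimizer.
\end{lemma}

\begin{proof}
By the triangle inequality, each component of a local minimizer is a local minimizer. Suppose that $\M(R+\partial u)<\M(R)$, with $\|u\|_{L^1}$ small. We may replace $u$ by a minimizer of this mass among all $u'$ with $|u'|\le|u|$. Let $d_R$ be the distance to $R$, and put $b(t)=\int_{\{d_R>t\}}|u|$. Comparison with $u1_{\{d_R\le t\}}$ gives $|Du|(\{d_R>t\})\le-b'(t)$ for almost every $t$. By the isoperimetric inequality, $b^{n/(n+1)}\le-Cb'$. So $b(t)=0$ for $t\ge C\|u\|_{L^1}^{1/(n+1)}$. Thus $u$ is a sum of functions supported in disjoint neighborhoods of the components of $R$. One of them lowers the mass of a component, which is a contradiction.
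\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Suppose that the theorem fails. We first observe:
\begin{enumerate}
\item[$(*)$] if $V$ is regular and $T$ is a current homologous to $\Gamma_1$ with $\spt T\subset\spt\|V\|$, then $T\in\mathcal R$ and $V=|T|$.
\end{enumerate}
Indeed, each component of the hypersurface given by Lemma \ref{immersion} is mapped into some $\Gamma_i$. Boundary goes to boundary and interior to interior, so the component is mapped diffeomorphically onto a component of $\Gamma_i$. These components have disjoint boundaries. By Definition \ref{def-ae}(c) and unique continuation, they are disjoint. So $V=|R|$ for a disjoint union $R$ with $\partial R=\gamma$. The cycle $T-R$ is supported in $R$, which has no closed components. Hence $T=R$, which proves $(*)$. By (F2), it follows that every local minimizer in $M$ homologous to $\Gamma_1$ belongs to $\mathcal R$.

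Let $S\in\mathcal R$ have the largest area. Write another member of $\mathcal R$ as $S+\partial v$, with $v$ supported in $M$. The function $v$ is not constant, and it is bounded because both hypersurfaces are smooth and embedded. Let $a<b$ be its least and largest values on $\hat M$. Reversing the orientation of $M$ if necessary, we may assume that $b>0$. Let $\Omega$ minimize $F(E)=\M(S+\partial1_E)$ among the sets $E\in\mathcal C$ with
\[
v-b+1\le1_E\le v-a,\qquad\text{that is,}\qquad\{v=b\}\subset E\subset\{v>a\}.
\]
Then $|\Omega|>0$.

Each of the four obstacles $\psi=0$, $1$, $v-b+1$, $v-a$ gives a local minimizer $S+\partial\psi$. Let $u-1_\Omega$ have compact support and small $L^1$ norm. By Lemma \ref{trunc} and \eqref{outer}, we can truncate $u$ by the four obstacles and then multiply it by $1_M$, without increasing $\M(S+\partial u)$. The result is a competitor for $\Omega$. So $T_\Omega$ is a local minimizer. Therefore $T_\Omega\in\mathcal R$ and $\M(T_\Omega)\le\M(S)$.

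For small $\eps>0$, let $E$ minimize $F$ on $\{E\in\mathcal C:\eps\le|E|\le2\eps\}$. If $F(E)\le\M(S)$, then $T_E$ is a local minimizer, because $S$ is one. So $T_E\in\mathcal R$. This is impossible for small $\eps$, since $\mathcal R$ is finite. Every sufficiently fine chain from $\varnothing$ to $\Omega$ has a member with volume in $[\eps,2\eps]$. Hence $\LL(\Omega)>\M(S)$.

The proof of Theorem \ref{thm-B} now gives a regular varifold $V=\lim|T_{E_k}|$ of mass $\LL(\Omega)$. A subsequence of $T_{E_k}$ converges to a current that is homologous to $\Gamma_1$ and supported in $\spt\|V\|$. By $(*)$, $V$ is induced by a member of $\mathcal R$. Its area exceeds $\M(S)$, which contradicts the choice of $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-A}]
The first assertion is Theorem \ref{thm-A} in a large ball. Let $n\le6$. By White's theorem \cite{W-gen}, outside a meager set of boundaries no compact minimal immersion has a non-zero Jacobi field vanishing on its boundary; see \cite{W-bumpy} for the passage to the smooth topology. By the implicit function theorem and separability, the non-degenerate immersions lie on countably many smooth branches $\gamma\mapsto\iota_\gamma$, defined on open sets of boundaries.

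Suppose that $\iota_\gamma$ is almost embedded and that $\iota_\gamma(x)=\iota_\gamma(q)$, with $x$ an interior point and $q\in\partial\Sigma$. Choose a small interior disc $U\ni x$ and a smaller compact neighborhood $I$ of $q$ in $\partial\Sigma$. For $\gamma'$ in a neighborhood $\mathcal O$ of $\gamma$, let $d_{\gamma'}:I\to\R$ be the signed distance from $\iota_{\gamma'}(\cdot)$ to $\iota_{\gamma'}(U)$. By Definition \ref{def-ae}(c), $d_\gamma$ does not change sign. So we may choose the sign so that $\min_Id_\gamma=0$. Countably many choices of branch, $U$, $I$, $\mathcal O$ and sign suffice.

It remains to see that the closed set $\{\gamma'\in\mathcal O:\min_Id_{\gamma'}=0\}$ has empty interior. Near a zero of $d_{\gamma'}$, push $\gamma'$ towards the negative side, with speed one at that point, speed at most one elsewhere, and very small support. The normal velocity of $\iota_{\gamma'}$ is a Jacobi field whose boundary values are small in $L^1$. By non-degeneracy it is small on $U$. So $\min_Id$ becomes negative.
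\end{proof}

\section{Proof of Theorem \ref{thm-ex}}\label{s-ex}

Let $\mathcal K$ be the catenoid $x_1^2+x_2^2=\cosh^2x_3$, with unit normal $\mathbf n$ pointing away from the axis. Let $h>0$ solve $h\tanh h=1$, and put $K=\mathcal K\cap\{|x_3|\le h\}$. The Jacobi field $\varphi=\langle x,\mathbf n\rangle=1-x_3\tanh x_3$ is positive inside $K$ and vanishes on $\partial K$. Put
\[
p=(1,0,0),\qquad D_\eps=K\cap\overline B_\eps(p),\qquad\gamma=\partial K\cup\partial D_\eps.
\]
Let $\Gamma_1$ be the union of $D_\eps$ and the two flat discs bounded by $\partial K$. Let $\Gamma_2=\overline{K\setminus D_\eps}$. Both are embedded and strictly stable. The three discs of $\Gamma_1$ can be oriented so that $\partial\Gamma_1=\partial\Gamma_2$. We show that, for small $\eps$, the only other compact immersed minimal surface with boundary $\gamma$ is the abstract disjoint union $K\sqcup D_\eps$.

The dilates $\lambda\mathcal K$ foliate a neighborhood of $p$. By the convex hull property and the maximum principle, a component bounded by $\partial D_\eps$ alone is $D_\eps$. By Schoen's theorem \cite{Sc}, a minimal surface bounded by two coaxial circles in parallel planes is a pair of discs or a piece of a catenoid. For $\partial K$ the only such piece is $K$, since $\lambda\cosh(h/\lambda)$ has a strict global minimum at $\lambda=1$.

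So suppose that, for a sequence $\eps\to0$, there is a connected minimal surface $\Sigma\ne\Gamma_2$ whose boundary consists of $\partial D_\eps$ and at least one circle of $\partial K$.

\emph{Step 1: $\Sigma$ converges to $K$.} Comparison with $\lambda\mathcal K$, $\lambda>1$, shows that $\Sigma$ lies in the solid bounded by $K$ and the two discs. Let $\eta$ be the outer conormal of $\Sigma$. Then
\begin{equation}\label{flux}
2\HH^2(\Sigma)=\int_{\partial\Sigma}\langle x,\eta\rangle,\qquad\int_\Sigma|\nabla x_3|^2=\int_{\partial\Sigma}x_3\eta_3.
\end{equation}
So $|\Sigma|$ subconverges to an integral varifold $W$ that is stationary off $\partial K$. By connectedness and monotonicity, $p\in\spt\|W\|$. By (F3), $W\ge|K|$.

Along $\partial K$ the solid is an acute wedge with one horizontal face. So $x_3\eta_3$ is at most its value for $K$, with equality only if $\eta$ is the conormal of $K$. The second identity in \eqref{flux} and $W\ge|K|$ then force $\partial K\subset\partial\Sigma$, and force $\eta$ to converge in $L^1(\partial K)$ to the conormal of $K$. By the first identity, $W=|K|$.

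Fix a small $r_0>0$. By (F4), outside a small neighborhood of $p$ the surface $\Sigma$ is the graph of $-u\mathbf n$ over $K\setminus B_{r_0}(p)$. Here $u\ge0$, $u=0$ on $\partial K$, and $u\to0$ smoothly. If $u\equiv0$, then $\Sigma$ lies in $K$, covers $K\setminus D_\eps$ once, and covers $D_\eps$ zero or two times. So it is $\Gamma_2$ or is disconnected, and both are excluded. Hence $u>0$ in the interior.

\emph{Step 2: the flux near $p$ is quadratically small.} Near $p$ define a function $s$ by $x\in e^{-s}\mathcal K$, and put $a=|Ds|^{-2}$. On $K$ we have $a=\varphi^2$. Consider the symmetric part of the derivative of the field $a\,Ds$. Its trace on the level surfaces of $s$ vanishes, because they are minimal. Its mixed tangential-normal entries vanish by the choice of $a$. Hence, on $\Sigma$,
\begin{equation}\label{almost-harmonic}
|\dv_\Sigma(a\nabla s)|\le C|\nabla s|^2.
\end{equation}

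Let $\beta\subset\Sigma$ be the curve over $K\cap\partial B_{2r_0}(p)$. Let $\Sigma'$ be the part of $\Sigma$ bounded by $\beta\cup\partial D_\eps$, which is connected. Put $t=\min_\beta s$, so that $t>0$ and $t\to0$. The Harnack inequality, the maximum principle in a thin collar of $\partial K$, and Schauder estimates give $\|u\|_{C^2}\le Ct$ on $K\setminus B_{2r_0}(p)$. So the Jacobi operator applied to $u$ is $O(t^2)$ there. Along $\beta$ we have $s=u/\varphi+O(t^2)$ in $C^1$. Both $u$ and $\varphi$ vanish on $\partial K$, so Green's identity for $u$ and $\varphi$ gives
\[
\int_\beta a\,\partial_\eta s=O(t^2).
\]

On $\Sigma'$ we have $0\le s\le Ct$ by the maximum principle, and $s=0$ on $\partial D_\eps$. Multiplying \eqref{almost-harmonic} by $s$ and integrating by parts, we get $\int_{\Sigma'}|\nabla s|^2\le Ct^2$. Integrating \eqref{almost-harmonic} over $\Sigma'\cap\{s>\sigma\}$ then gives $\int_{\Sigma'\cap\{s=\sigma\}}|\nabla s|\le Ct^2$ for almost every $\sigma\in(0,t)$. By the coarea formula, for every interval $I\subset(0,t)$,
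\begin{equation}\label{energy}
\int_{\Sigma'\cap\{s\in I\}}|\nabla s|^2\le Ct^2|I|.
\end{equation}

\emph{Step 3: contradiction.} Let $\delta=\kappa t^2$, with $\kappa$ a large constant. For $j\delta\le t/2$, let $b_j$ be the area of $\Sigma'\cap\{|s-t/2|<j\delta\}$. As $\Sigma'$ is connected, it contains a point with $s=t/2$. Monotonicity gives $b_1\ge c\delta^2$.

Suppose that $(j+1)\delta\le t/2$. Let $\chi$ be the piecewise linear function of $s$ that equals one for $|s-t/2|\le j\delta$ and zero for $|s-t/2|\ge(j+1)\delta$. The Sobolev inequality and \eqref{energy} give
\[
b_j\le C\Big(\int_{\Sigma'}|\nabla\chi|\Big)^2\le C\,b_{j+1}\,\frac{t^2}{\delta}\le\frac12\,b_{j+1},
\]
if $\kappa$ is large. Therefore $\HH^2(\Sigma')\ge c\,t^4\,2^{c/t}$, which tends to infinity as $t\to0$. This contradicts \eqref{flux}, and Theorem \ref{thm-ex} is proved. \qed

\end{document}
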